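\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\risk}{\mathfrak{R}_{NT}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\begin{document}

\title{A Sharp Threshold for Inference with Grouped Fixed-Effects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider nonlinear panel data models in which unobserved heterogeneity is an unknown function of a $d$-dimensional individual type and of unrestricted time effects. Existing theory for grouped fixed-effects (GFE) in these models gives rates of convergence but no confidence intervals. We construct a debiased GFE estimator whose expansion has no incidental parameter terms. When heterogeneity has smoothness $\beta\geq1$ in the type, the estimator is asymptotically normal and correctly centered at rate $\sqrt{NT}$, provided $\sqrt{NT}\,(T^{-\beta}+N^{-2\beta/d})\to0$. We prove that this condition is also necessary, for any estimator that is to be uniformly valid in probit or logit models. We obtain exact minimax rates in part of the region where the condition fails, and show that injective moments cannot be dispensed with.

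\bigskip
\noindent\textbf{JEL codes:} C14, C23, C38.

\noindent\textbf{Keywords:} Unobserved heterogeneity, panel data, grouped fixed-effects, incidental parameters, minimax rates.
\end{abstract}

\section{Introduction}

Applied researchers often control for time-varying unobservables by sorting individuals into groups and including group-period effects. Bonhomme, Lamadon and Manresa (2022, BLM hereafter) justify this practice in likelihood models where heterogeneity is a Lipschitz function of a $d$-dimensional type, and also depends on time effects of unrestricted dimension. Their Theorem 2 expands the two-step grouped fixed-effects (GFE) estimator with $K$ groups as a linear term plus a remainder of order
\begin{equation}\label{eq:blm}
\frac1T+\frac KN+K^{-2/d}.
\end{equation}
This bound always exceeds $(NT)^{-1/2}$, so it does not support inference. Root-$NT$ inference has since been obtained in \emph{linear} regressions whose time effects are also low-dimensional (Beyhum and Mugnier, 2024, Freeman and Kristensen, 2026a).\footnote{Freeman and Weidner (2023) give rates in the linear model, and Chen and Freeman (2026) treat weak factors. For nonlinear models, Freeman and Kristensen (2026b) establish identification and consistency.} To our knowledge, neither a root-$NT$ result nor a lower bound is available for the nonlinear model.

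In this paper we determine when root-$NT$ inference is possible. Let $\beta\geq1$ be the smoothness of heterogeneity in the type, with $\beta=1$ the Lipschitz case. The answer depends only on
\begin{equation}\label{eq:Delta}
\Delta_{NT}=\sqrt{NT}\left(T^{-\beta}+N^{-2\beta/d}\right).
\end{equation}
If $\Delta_{NT}\to0$, a \emph{debiased GFE} estimator is asymptotically equivalent to the linear term in BLM's expansion. This holds for general smooth likelihoods, static or dynamic. If $\Delta_{NT}\not\to0$, no estimator has this property uniformly over probit or logit models. If $\Delta_{NT}$ is unbounded, none is even uniformly root-$NT$ consistent. When $N$ and $T$ are proportional, the condition $\Delta_{NT}\to0$ reads $\beta>\max(1,d/2)$.

The estimator addresses the three terms in (\ref{eq:blm}) in turn. To remove $K/N$, we approximate the profile score by a polynomial in group means and estimate this polynomial without bias. This follows the logic of higher-order influence functions (Robins \textit{et al.}, 2008) and of higher-order orthogonality (Bonhomme, Jochmans and Weidner, 2024, Bonhomme \textit{et al.}, 2026). To remove $1/T$, we treat moments from separate blocks of periods as repeated measurements of the type, as in the polynomial errors-in-variables model of Hausman \textit{et al.} (1991). To reduce $K^{-2/d}$, we fit polynomials within groups. We write the fit with determinants in place of matrix inverses. The estimating equation then remains a polynomial, and its bias can be bounded whatever the distribution of types in the group. This is what allows us to reach the threshold with no logarithmic loss.

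The two terms in (\ref{eq:Delta}) reflect two obstacles. The term $N^{-2\beta/d}$ arises even when types are observed. It is the panel counterpart of a threshold known for quadratic functionals and residual variances (Birg\'e and Massart, 1995, Robins \textit{et al.}, 2009, Shen \textit{et al.}, 2020). The term $T^{-\beta}$ is specific to latent types: heterogeneity can oscillate on a scale that the moments do not resolve.

Section \ref{sec:setup} describes the model and the estimator, and Section \ref{sec:asy} contains the expansion and the lower bounds. Section \ref{sec:ext} gives exact rates in the Lipschitz case and examines the role of the moments. The appendix proves these results, using technical lemmas that are proved in the supplemental material.

\section{Debiased grouped fixed-effects}\label{sec:setup}

For $i=1,\dots,N$ and $t=1,\dots,T$, let $Z_{it}$ collect the outcome $Y_{it}$, its lag if the model is dynamic, covariates $X_{it}$, and any auxiliary measurements. Individual $i$ has a latent type $\xi_i$. Given $X_{it}$, $\xi_i$ and the past, the log-density of $Y_{it}$ is
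\[
\ell_{it}(\alpha,\theta)=\ln f(Y_{it}\,|\,Y_{i,t-1},X_{it},\alpha,\theta),
\]
evaluated at $\theta=\theta_0$ and $\alpha=\alpha(\xi_i,\lambda_{t0})$. We condition on the time effects $\lambda_{t0}$ throughout, leave them unrestricted, and write $\alpha_t(\xi)=\alpha(\xi,\lambda_{t0})$. The vectors $(\xi_i,Z_{i1},\dots,Z_{iT})$ are i.i.d.\ across $i$. We write $\E_\xi$ for expectation given $\xi_i=\xi$, and $\overline\ell_t(\xi,\alpha,\theta)=\E_\xi\,\ell_{it}(\alpha,\theta)$.

Let $n=\min(N,T)\to\infty$. Positive constants $c$ and $C$ do not depend on $N$, $T$ or $t$, but may depend on the order of a derivative or a moment. The data generating process (DGP) may change with $(N,T)$ as long as the constants in the assumptions do not, so all results are uniform.

\subsection{Main assumptions}

Fix $\beta\geq1$, and let $p$ be the largest integer strictly below $\beta$. A function on $[0,1]^d$ is \emph{$\beta$-smooth} if its derivatives up to order $p$ are bounded by $C$, and those of order $p$ are H\"older continuous with exponent $\beta-p$ and constant $C$. The two main assumptions parallel those of BLM. Regularity conditions follow in Section \ref{sec:asy}.

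\begin{assumption}[heterogeneity]\label{a:het}
$\xi_i\in[0,1]^d$. For every multi-index $\gamma$, the derivative $\partial^\gamma\overline\ell_t(\xi,\alpha,\theta)$ with respect to $(\alpha,\theta)$ is $\beta$-smooth in $\xi$, uniformly in $t,\alpha,\theta$. If $\beta>1$, then $\xi_i$ has a density bounded by $C$.
\end{assumption}

The density need not be continuous or bounded away from zero. When $\beta=1$, the distribution of types is arbitrary.

Next, split the periods into a first and a second half. Cut each half into $L$ consecutive intervals of nearly equal length, and delete $\lceil(\ln n)^2\rceil$ periods at both ends of each interval. We call the resulting sets \emph{blocks}. The number $L$ is fixed and is specified below.

\begin{assumption}[injective moments]\label{a:inj}
There is a $\beta$-smooth $\varphi:[0,1]^d\to\RR^r$ with $\|\varphi(\xi)-\varphi(\xi')\|\geq c\|\xi-\xi'\|$. For each block $B$ there is a known function $h_i^B\in\RR^r$ of $(Z_{it})_{t\in B}$ such that $\varphi_B(\xi)=\E_\xi\, h_i^B$ is $\beta$-smooth and $\E_\xi\|h_i^B-\varphi(\xi)\|^j\leq CT^{-j/2}$ for every $j\geq1$.
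\end{assumption}

The leading case is a block average of some function $h(Z_{it})$. The means $\varphi_B$ may differ across blocks, as they will when time effects are present. There may be more moments than dimensions, $r>d$. Neither $\varphi$ nor $\varphi_B$ is known.

\subsection{Examples}

Consider BLM's probit model, $Y_{it}=\mathbf 1\{X_{it}'\theta_0+\alpha_t(\xi_i)+U_{it}\geq0\}$ with $X_{it}=\mu_t(\xi_i)+V_{it}$ and independent standard normal shocks. Here $\overline\ell_t$ is an infinitely differentiable function of $(\alpha_t(\xi),\mu_t(\xi),\alpha,\theta)$. The smoothness condition in Assumption \ref{a:het} therefore holds when $\alpha_t$ and $\mu_t$ are $\beta$-smooth. Block means of $(Y_{it},X_{it})$ are natural moments.

A second example is the linear model $Y_{it}=X_{it}'\theta_0+\alpha_t(\xi_i)+U_{it}$. With twice differentiable heterogeneity and low-dimensional time effects, Beyhum and Mugnier (2024) obtain asymptotic normality when $\max(N,T)=o(n^3)$, up to logarithms. For $\beta=2$ and $d=1$, our condition $\Delta_{NT}\to0$ means $N=o(T^3)$ and $T=o(N^7)$. It applies to both examples and does not restrict the time effects.

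\subsection{Estimator}

Set $q=\lceil20\beta d\rceil$ and $L=1+(q+1)p$. Split the individuals into two halves as well. A \emph{fold} consists of one half $\cI$ of the individuals, called the estimation sample, and one half $\cT$ of the periods. The individuals outside $\cI$ form the pilot sample. Each of the four folds takes its moments from the $L$ blocks outside $\cT$. We denote the moment from the first of these blocks by $h_i^*$, and label the other blocks $B(j,l)$, for $j=0,\dots,q$ and $l=1,\dots,p$.

\paragraph{First step: classification.} Given a nominal number of groups $K$, let $b=K^{-1/d}$. The \emph{groups} are the cubes of a grid of side $b$ in $\RR^r$, and $k_i$ is the group containing $h_i^*$. Group $k$ has center $c_k$ and $N_k$ members in $\cI$. We merge groups into \emph{coarse cubes} of side $\rho=b\lceil n^{-1/(5d)}/b\rceil$. A coarse cube is \emph{active} if it has at least $\sqrt n$ pilot members.

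\paragraph{Second step: pilot estimation.} We run ordinary GFE on the pilot sample, using the active coarse cubes $g$. That is, $\widetilde\theta$ maximizes
\[
\sum_{\cT}\ \sum_{g\text{ active}}\ \sum_{t\in\cT}\ \max_\alpha\sum_{i\in g,\,i\notin\cI}\ell_{it}(\alpha,\theta),
\]
where the outer sum is over the two halves of the periods, and $\widetilde\alpha_{gt}$ is the inner maximizer at $\widetilde\theta$. For $i$ in $g$, let $M_{it}$ stack the constant $1$ and the derivatives $\partial^\gamma\ell_{it}(\widetilde\alpha_{gt},\widetilde\theta)$, $1\leq|\gamma|\leq q$. Let $\widetilde m_t$ be the pilot mean of $M_{it}$ in $g$. We leave the index $g$ implicit from now on.

For a vector $m$ of the same form as $M_{it}$, let $\ell_m(a,v)=\sum_{1\leq|\gamma|\leq q}m_\gamma(a,v)^\gamma/\gamma!$. Near $(m,v)=(\widetilde m_t,0)$, let $a(m,v)$ be the solution near zero of $\partial_a\ell_m(a,v)=0$. The profile score is $\Psi(m,v)=\partial_v\ell_m(a(m,v),v)$. We denote by $P_t(m,v)$ its Taylor polynomial of order $q$ at $(\widetilde m_t,0)$. As the first coordinate of $m$ is $1$, there is a unique symmetric $q$-linear map $A_{t,v}$ with $A_{t,v}(m,\dots,m)=P_t(m,v)$.

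\paragraph{Third step: debiased estimation.} Fix a group $k$ and a set $\mathcal C$ of $d$ among the $r$ coordinates of the moments. For $j=0,\dots,q$, let $u_i^j$ list the $R=\binom{d+p}{d}$ monomials of degree at most $p$ in these coordinates, starting with $1$. Each factor of a monomial is taken from a different block: the entry with indices $e_1\leq\dots\leq e_l$ is
\[
\prod_{a=1}^l\big(h^{B(j,a)}_{i,e_a}-c_{k,e_a}\big)\big/b .
\]
For a measure $\nu$ on individual records, write $\nu[\cdot]$ for its integral, and define
\[
G^j=\nu[u^ju^{0\prime}],\qquad \widehat M_t^j=\nu[M_tu^{0\prime}]\,\adj(G^j)\,u^j ,
\]
where $\adj$ is the adjugate. Thus $\widehat M^j_t$ is $\det G^j$ times the fitted value from regressing $M_t$ on $u^j$ with instruments $u^0$. Averaging over the sets $\mathcal C$, let
\begin{equation}\label{eq:Lambda}
\Lambda(\nu,v)=\avg_{\mathcal C}\frac1{|\cT|}\sum_{t\in\cT}\nu\big[A_{t,v}(\widehat M_t^1,\dots,\widehat M_t^q)\big],\qquad w(\nu)=\avg_{\mathcal C}\prod_{j=1}^q\det G^j .
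\end{equation}
The functional $\Lambda$ is a homogeneous polynomial of degree $\bar q=1+qR$ in $\nu$. Writing products of integrals as multiple integrals and symmetrizing gives a kernel $\Gamma$ with $\Lambda=\int\Gamma\,d\nu^{\otimes\bar q}$. Let $U_k(v)$ be the average of $\Gamma$ over all sets of $\bar q$ distinct members of group $k$ in $\cI$.

A group is \emph{retained} if it lies in an active cube, has a pilot member, and has $N_k\geq\bar q$. Its weight is then $\omega_k=1/\max(\widetilde w_k,\eta)$, where $\widetilde w_k$ is $w$ evaluated at the empirical distribution of its pilot members, and $\eta$ is given below. Other groups have $\omega_k=0$. The debiased GFE estimator $\widehat\theta$ is the root of
\[
\widehat S(\theta)=\sum_{\text{folds}}\frac{|\cT|}{NT}\sum_kN_k\,\omega_k\,U_k(\theta-\widetilde\theta)
\]
closest to the pilot estimate of the first fold.\footnote{If a step is undefined, for instance because a pilot Hessian is singular, set $\widehat\theta$ to any fixed value. The proofs show that this has probability tending to zero.}

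When $\beta=1$ the construction simplifies. Then $u^j=1$ and $w=1$, and $U_k(v)$ is the unbiased U-statistic for the time average of $P_t(\cdot,v)$ evaluated at the group mean of $M_{it}$.

\paragraph{Choice of $K$.} Let $\kappa=N/K$ and $\eta=1$ if $\beta=1$. Let $\kappa=\min(N/K,\,b\sqrt T)$ and $\eta=1/\ln\kappa$ if $\beta>1$. We require
\begin{equation}\label{eq:K}
n^{1/5}\leq K\leq T^{d/2},\qquad\kappa\to\infty .
\end{equation}
The divergence of $\kappa$ can be arbitrarily slow, so groups may be almost as small as the data allow.

\section{Asymptotic properties}\label{sec:asy}

We start with two lemmas. The first says that few individuals belong to unusually small groups.

\begin{lemma}\label{l:count}
Let Assumption \ref{a:inj} hold. Partition $\RR^r$ into a grid of cubes of side $a\in[T^{-1/2},1]$. For $0<\zeta\leq1$, the cubes that contain $h_i^*$ with probability at most $\zeta a^d$ have total probability at most $C\zeta^{1/2}$.
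\end{lemma}

The second is a H\"older version of the determinant estimate of Bombieri and Pila (1989). It takes the place of the usual lower bound on the eigenvalues of a local design matrix. Let $\sigma=\sum_{|\gamma|\leq p}|\gamma|$, where $\gamma$ ranges over multi-indices in $d$ variables.

\begin{lemma}\label{l:det}
Let $f_0,\dots,f_R$ be $\beta$-smooth, and let $\xi^0,\dots,\xi^R\in[0,1]^d$ be within distance $\varrho$ of each other. Then $\big|\det[f_j(\xi^l)]_{j,l}\big|\leq C\varrho^{\sigma+\beta}$.
\end{lemma}

\subsection{Expansion and inference}

\begin{assumption}[regularity]\label{a:reg}\leavevmode
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=2pt]
\item The parameter spaces $\mathcal A$ and $\Theta$ are compact and convex, and contain the balls of radius $c$ around $\alpha_t(\xi)$ and $\theta_0$. The function $\ell_{it}$ is infinitely differentiable, and $\E_\xi\sup_{\alpha,\theta}|\partial^\gamma\ell_{it}|^j\leq C$ for every $\gamma$ and $j$.
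\item Given $X_{it}$, the past, and $\xi_i=\xi$, the score at $(\alpha_t(\xi),\theta_0)$ has mean zero and satisfies the information equality.
\item Given $\xi_i=\xi$, the process $(Z_{it})_t$ is absolutely regular, with coefficient at most $Ce^{-cj}$ at lag $j$.
\item $-\partial^2_{\alpha\alpha'}\overline\ell_t\geq cI$ everywhere. The target log-likelihood $\mathcal L(\theta)=\frac1T\sum_t\E\max_\alpha\overline\ell_t(\xi_i,\alpha,\theta)$ satisfies $\mathcal L(\theta_0)-\mathcal L(\theta)\geq c\|\theta-\theta_0\|^2$ on $\Theta$.
\end{enumerate}
\end{assumption}

These conditions and those of BLM are not nested. We ask for more derivatives and moments, for geometric mixing, and for informative moments in each block. We do not ask for stationarity, for almost sure bounds on the Hessian, or for smoothness of the scores' conditional means in $h_i$.

Evaluating all derivatives at $(\alpha_t(\xi),\theta_0)$, let $J_t(\xi)=-\partial^2_{\alpha\alpha'}\overline\ell_t$ and $\Pi_t(\xi)=(\partial^2_{\theta\alpha'}\overline\ell_t)J_t^{-1}$, and define
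\[
s_{it}=\partial_\theta\ell_{it}+\Pi_t(\xi_i)\,\partial_\alpha\ell_{it},\qquad H_t(\xi)=-\partial^2_{\theta\theta'}\overline\ell_t-\Pi_tJ_t\Pi_t'.
\]
Then $s_i=\frac1T\sum_ts_{it}$ and $H=\frac1T\sum_t\E H_t(\xi_i)$ are the score and information in BLM's expansion. Since $-H$ is the Hessian of $\mathcal L$ at $\theta_0$, part (iv) gives $H\geq cI$.

\begin{theorem}\label{t:upper}
Let Assumptions \ref{a:het}--\ref{a:reg} hold, let $\ln(NT)=O(\ln n)$, and let $K$ satisfy (\ref{eq:K}). Then
\begin{equation}\label{eq:exp}
\widehat\theta=\theta_0+H^{-1}\frac1N\sum_{i=1}^Ns_i+O_p\big(\eta^{-1}K^{-2\beta/d}\big)+o_p\Big(\frac1{\sqrt{NT}}\Big).
\end{equation}
Moreover, $\widehat H=-\partial\widehat S(\widehat\theta)/\partial\theta'=H+o_p(1)$.
\end{theorem}

Neither $1/T$ nor $K/N$ appears in (\ref{eq:exp}). In the Lipschitz case, taking $K=\min(T^{d/2},N/\kappa_0)$ gives a remainder of order $1/T+(\kappa_0/N)^{2/d}$, where $\kappa_0\to\infty$ as slowly as desired. The best order in (\ref{eq:blm}) is $1/T+N^{-2/(d+2)}$.

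\begin{corollary}\label{c:normal}
Let Assumptions \ref{a:het}--\ref{a:reg} hold, and suppose that $\Delta_{NT}\to0$. Take $b=\kappa_0(T^{-1/2}+N^{-1/d})$, where $\kappa_0\to\infty$, $\kappa_0=O(\ln n)$, and $\kappa_0^{2\beta+1}\Delta_{NT}\to0$. Then
\begin{equation}\label{eq:clt}
\sqrt{NT}\,H^{1/2}(\widehat\theta-\theta_0)\overset{d}{\to}\mathcal N(0,I),
\end{equation}
and $\widehat H^{-1}$ is a consistent estimator of the variance $H^{-1}$.
\end{corollary}

\subsection{Lower bounds}

For a given likelihood, let $\mathcal P$ be the set of DGPs that satisfy Assumptions \ref{a:het}--\ref{a:reg} with given constants. The \emph{minimax error} $\risk$ is the infimum of the numbers $x$ for which some estimator $\check\theta$ satisfies
\[
\sup_{\PP\in\mathcal P}\PP\big(\|\check\theta-\theta_0\|>x\big)\leq1/4 .
\]
By the \emph{binary choice model} we mean $X_{it},Y_{it}\in\{-1,1\}$ and $\ell_{it}=\ln F(Y_{it}(X_{it}\theta+\alpha))$, where $F$ is the normal or the logistic cdf, $\mathcal A=\Theta=[-2,2]$, and $r=d$. In this model we take the constants $C$ in the assumptions large enough, and the constants $c$ small enough, depending only on $\beta$, $d$ and $L$.

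\begin{theorem}\label{t:lower}
(a) For any likelihood, if $\ln(NT)=O(\ln n)$ then
\[
\risk=O\big((NT)^{-1/2}+T^{-\beta}+N^{-2\beta/d}\big).
\]
(b) In the binary choice model, for all large $n$,
\begin{equation}\label{eq:lb}
\risk\geq c\Big[(NT)^{-1/2}+(N^2T)^{-\frac{2\beta}{4\beta+d}}+\min\Big\{T^{-\beta},\,(NT)^{-\frac{4\beta}{8\beta+d}}\Big\}\Big].
\end{equation}
(c) In the binary choice model, if $\Delta_{NT}\not\to0$ then no estimator satisfies (\ref{eq:clt}) along every sequence of DGPs in $\mathcal P$.
\end{theorem}

Parts (b) and (c) hold for any fixed number of blocks, so they are not a consequence of how our estimator splits the sample. Combining the two theorems gives the threshold.

\begin{corollary}\label{c:sharp}
In the binary choice model:
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item An estimator that satisfies (\ref{eq:clt}) along every sequence in $\mathcal P$ exists if and only if $\Delta_{NT}\to0$.
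\item $\risk=O((NT)^{-1/2})$ if and only if $\Delta_{NT}=O(1)$.
\item $\risk\asymp T^{-\beta}$ when $\max(T^{2\beta-1},T^{d/2})\leq N\leq T^{2\beta-1+d/4}$.
\end{enumerate}
\end{corollary}

For example, with a scalar type and Lipschitz heterogeneity, (\ref{eq:clt}) is attainable exactly when $N=o(T)$ and $T=o(N^3)$. In particular, when $N\asymp T$ no bias correction can deliver (\ref{eq:clt}) uniformly under the Lipschitz condition alone. Any $\beta>1$ is enough.

\section{Complements and extensions}\label{sec:ext}

\subsection{Exact rates in the Lipschitz case}

When $T$ is large relative to $N^{4/d-1}$, the bounds of Theorem \ref{t:lower} for $\beta=1$ need not match. One can then do better than debiased GFE by using only unusually close pairs of individuals, as Shen \textit{et al.} (2020) do for variance estimation. In a nonlinear model each pair has to be supplemented by other members of its group.

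\begin{theorem}\label{t:pairs}
Let $\beta=1$. Restrict $\mathcal P$ to DGPs in which $\xi_i$ has a density bounded by $C$, and $H_t(\xi)\geq cI$ for all $t,\xi$. Suppose that $N=O(T^{1+d/4})$ and $T=O(N^{6/d-1/2})$. Then, for any likelihood,
\[
\risk=O\Big((NT)^{-1/2}+T^{-1}+(N^2T)^{-\frac2{4+d}}\Big),
\]
and in the binary choice model this order is exact.
\end{theorem}

When $N\asymp T$ and $d=1,2,3,4$, the minimax rates are therefore $N^{-1}$, $N^{-1}$, $N^{-6/7}$ and $N^{-3/4}$. The best rates given by (\ref{eq:blm}) are $N^{-2/3}$, $N^{-1/2}$, $N^{-2/5}$ and $N^{-1/3}$.

\subsection{The role of the moments}

One may ask whether the types could be learned from the whole panel, with no need for Assumption \ref{a:inj}. One may also ask whether the term $T^{-\beta}$ depends on the moments used to prove (\ref{eq:lb}), which are not time averages.

\begin{proposition}\label{p:mom}
Consider the binary choice model, with $n$ large.
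\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item If Assumption \ref{a:inj} is dropped, then $\risk\geq c\,(NT)^{-4\beta/(8\beta+d)}$.
\item If the moments are required to be block averages of auxiliary measurements that are i.i.d.\ $\mathcal N(\xi_i,I)$ over time, then (\ref{eq:lb}) holds with its last term divided by $(\ln N)^{2\beta}$.
\end{enumerate}
\end{proposition}

By part (a), without injective moments uniform root-$NT$ consistency is impossible for every $\beta$ and $d$, and for any relative size of $N$ and $T$. By part (b), the exponents in (\ref{eq:Delta}) cannot be improved for Gaussian time averages either.

\section{Conclusion}

With injective moments and unrestricted time effects, standard root-$NT$ inference in nonlinear panel data models is available when $\Delta_{NT}\to0$, and in general only then. Within this range, a suitably debiased GFE estimator loses nothing to first order from not observing the types.

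Some questions remain open. Where $\Delta_{NT}\to\infty$, we have determined the minimax rate only in the ranges of Corollary \ref{c:sharp}(c) and Theorem \ref{t:pairs}. The rate elsewhere may be delicate, as it is for variance estimation with observed regressors (Aronow and Lopatto, 2026). Our estimator takes $\beta$ and $d$ as known. Its order $q$ was chosen to simplify the proofs, and we have not studied its finite-sample behavior. Lastly, our lower bounds use high-dimensional time effects, so they do not apply when $\lambda_{t0}$ is assumed to be low-dimensional.

\appendix
\setcounter{equation}{0}\renewcommand{\theequation}{A\arabic{equation}}
\setcounter{lemma}{0}\renewcommand{\thelemma}{A\arabic{lemma}}
\bigskip
\begin{center}{\Large APPENDIX}\end{center}

\paragraph{\underline{Proof of Lemma \ref{l:count}.}}
Let $y\geq1$. Since $\varphi$ is Lipschitz, at most $Cy^ra^{-d}$ cubes lie within distance $ya$ of $\varphi([0,1]^d)$. By Markov's inequality, $h_i^*$ falls in some other cube with probability at most $Cy^{-r}$. The total probability in the lemma is thus at most $C\zeta y^r+Cy^{-r}$. Take $y^r=\zeta^{-1/2}$.

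\paragraph{\underline{Proof of Lemma \ref{l:det}.}}
We may assume $\varrho\leq\sqrt d$. By Taylor's theorem, column $l$ equals $\sum_{|\gamma|\leq p}v_\gamma(\xi^l-\xi^0)^\gamma$ plus a remainder of norm $O(\varrho^\beta)$, where the vectors $v_\gamma$ are bounded and do not depend on $l$. Expand the determinant by multilinearity. A term that uses some $v_\gamma$ twice vanishes. There are $R+1$ columns and only $R$ multi-indices, so any other term uses one remainder, plus one more for each $\gamma$ that it omits. As $\beta>|\gamma|$, it is $O(\varrho^{\sigma+\beta})$.

\paragraph{\underline{Proof of Theorem \ref{t:upper}.}}
Let $\epsilon=\rho^{1/2}\asymp n^{-1/(10d)}$. Condition (\ref{eq:K}) implies $T^{-1/2}\leq b\leq\rho$ and $b\geq1/n$ for large $n$. Hence $\epsilon^q\leq Cb^{2\beta}$. Also, $\eta^{-1}\leq C\ln n$.

Fix a fold. The set $\cT$ and the $L$ blocks outside it are separated by at least $(\ln n)^2$ periods. By Assumption \ref{a:reg}(iii), the law of the corresponding data, for all individuals together, is within $CNe^{-c(\ln n)^2}=o(1)$ in total variation of the law under which these $L+1$ stretches are independent given $\xi_i$. Statements in probability about these data can therefore be proved under the latter law. We use it throughout for the estimation sample, and for the pilot sample in the proofs of Lemmas \ref{l:pilot} and \ref{l:weights}.

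Let $W_i$ collect $\xi_i$ and the $L$ moments, and let $O_i=(W_i,(Z_{it})_{t\in\cT})$. Let $\pi_k=\Pr(k_i=k)$, let $\nu_k$ be the law of $O_i$ given $k_i=k$, and let $w_k=w(\nu_k)$. Define
\[
D_i=1+\sqrt T\,\textstyle\sum_B\|h_i^B-\varphi(\xi_i)\|,
\]
with the sum over the $L$ blocks. All moments of $D_i$ given $\xi_i$ are bounded. We write $V_k$ for any quantity of the form $C\,\E[D_i^C\,|\,k_i=k]$. A product of such quantities is bounded by another one, and all moments of $V_{k_i}$ are bounded. In group $k$, let $\overline u^j(\xi)$ be $u^j$ with each $h^B$ replaced by $\varphi_B(\xi)$. Then
\begin{equation}\label{eq:basic}
\|\varphi(\xi_i)-c_k\|\leq CbD_i,\qquad\|u_i^j\|\leq CD_i^p,\qquad\|u_i^j-\overline u^j(\xi_i)\|\leq CD_i^p/(b\sqrt T).
\end{equation}
We will also use a consequence of Davydov's covariance inequality and Assumption \ref{a:reg}(iii). If $x_t$ is a function of the $W_i$'s and the period-$t$ data of a bounded number of individuals, then
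\begin{equation}\label{eq:mix}
\E\Big[\Big\|\frac1{|\cT|}\sum_{t\in\cT}\big(x_t-\E[x_t\,|\,W]\big)\Big\|^2\,\Big|\,W\Big]\leq\frac CT\max_t\E\big[\|x_t\|^4\,|\,W\big]^{1/2}.
\end{equation}

Let $v_0=\theta_0-\widetilde\theta$. Holding the pilot quantities fixed, let $m_t(\xi)=\E_\xi M_{it}$, which is $\beta$-smooth. We need three technical lemmas.

\begin{lemma}\label{l:pilot}
There is an event determined by the pilot sample, with probability tending to one, on which $\|v_0\|\leq C\epsilon$, and on which the following holds in all active cubes. The centers $c_k$ and the coefficients of $P_t$ are bounded, and for every $t\in\cT$ and every possible value of $W_i$ with $h_i^*$ in the cube:
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item $\|m_t(\xi_i)-\widetilde m_t\|+\|\partial_vP_t(m_t(\xi_i),0)+H_t(\xi_i)\|\leq C\epsilon D_i$;
\item $\|P_t(m_t(\xi_i),v_0)\|\leq C(\epsilon D_i)^q$;
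\item $\E\big[\|\partial_mP_t(\widetilde m_t,v_0)(M_{it}-m_t(\xi_i))-s_{it}\|^4\,\big|\,W_i\big]\leq C(\epsilon D_i)^4$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:bias}
Let $c_k$ be bounded, and let $P_t^*$ be polynomials of degree at most $q$ with bounded coefficients. Let $\Lambda^*$ be the functional in (\ref{eq:Lambda}) built from $P_t^*$, with $M_t$ replaced by $m_t(\xi)$. For every probability distribution $\nu$ of $W$ under which $h^*$ lies in group $k$,
\[
\Big\|\Lambda^*(\nu)-w(\nu)\frac1{|\cT|}\sum_{t\in\cT}\nu\big[P_t^*(m_t(\xi))\big]\Big\|\leq C\Big(b^{2\beta}+\frac1T\Big)\nu[D^C].
\]
If $u^j$ is replaced by $\overline u^j(\xi)$ in $\Lambda^*$ and $w$, the bound holds without the term $1/T$.
\end{lemma}

\begin{lemma}\label{l:weights}
$|\cI|^{-1}\sum_{i\in\cI}(\omega_{k_i}w_{k_i}-1)^2=o_p(1)$.
\end{lemma}

Let $S(v)=|\cI|^{-1}\sum_kN_k\omega_kU_k(v)$, and let $s_i^\cT$ and $H^\cT(\xi)$ be the averages of $s_{it}$ and $H_t(\xi)$ over $\cT$. The theorem will follow from two expansions:
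\begin{align}
&S(v_0)=\frac1{|\cI|}\sum_{i\in\cI}s_i^\cT+O_p(b^{2\beta}/\eta)+o_p\big((NT)^{-1/2}\big),\label{eq:score}\\
&\sup_{\|v\|\leq2\epsilon^{1/2}}\big\|\partial_vS(v)+\E H^\cT(\xi_i)\big\|=o_p(1).\label{eq:jac}
\end{align}
We work on the event of Lemma \ref{l:pilot}, and condition on the pilot sample and on the labels $(k_i)_{i\in\cI}$. The weights $\omega_k\leq1/\eta$ are then fixed, and the $O_i$ are independent with laws $\nu_{k_i}$.

\medskip\noindent\underline{To show (\ref{eq:score})}, apply Hoeffding's decomposition in each retained group:
\[
U_k(v_0)=\Lambda(\nu_k,v_0)+\frac1{N_k}\sum_{i\in\cI:\,k_i=k}\psi_k(O_i)+\Xi_k .
\]
Here $\psi_k(O)=\bar q\,\{\E\,\Gamma(O,O_2,\dots,O_{\bar q})-\Lambda(\nu_k,v_0)\}$ is the influence function of $\Lambda$ at $\nu_k$. The remainder $\Xi_k$ has mean zero, and $\E\|\Xi_k\|^2\leq CN_k^{-2}\,\E\|\Gamma\|^2$. We treat the three terms in turn.

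\emph{The mean.} The functional $\Lambda$ depends on $\nu$ only through $\nu[u^1\otimes\dots\otimes u^q]$, $\nu[u^ju^{0\prime}]$ for $j\geq1$, and $\nu[M_tu^{0\prime}]$. In each of these products the factors come from different stretches of periods, none of which is the block that determines $k_i$. So $\Lambda(\nu_k,v)$ and $w_k$ are unchanged if $u^j$ and $M_t$ are replaced by $\overline u^j(\xi)$ and $m_t(\xi)$. The second part of Lemma \ref{l:bias} and Lemma \ref{l:pilot}(b) then give $\|\Lambda(\nu_k,v_0)\|\leq b^{2\beta}V_k$. The contribution of these terms to $S(v_0)$ is $O_p(b^{2\beta}/\eta)$.

\emph{The remainder.} The kernel $\Gamma$ is an average over $t$ of terms that are affine in each individual's $M_{it}$. Hence $\overline\Gamma=\E[\Gamma\,|\,W_1,\dots,W_{\bar q}]$ is the kernel of $\Lambda^*$ with $P_t^*=P_t(\cdot,v_0)$. For nonempty $Q\subset\{1,\dots,\bar q\}$, let $\nu_Q$ be the uniform distribution on $(W_l)_{l\in Q}$. The polarization identity gives
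\[
\overline\Gamma=\frac1{\bar q!}\sum_Q(-1)^{\bar q-|Q|}\,|Q|^{\bar q}\,\Lambda^*(\nu_Q).
\]
Lemma \ref{l:bias} applies to each $\nu_Q$. Using Lemma \ref{l:pilot}(b) again,
\begin{equation}\label{eq:gbar}
\|\overline\Gamma\|\leq C(b^{2\beta}+1/T)\textstyle\sum_lD_l^C .
\end{equation}
Together with (\ref{eq:mix}), this yields $\E\|\Gamma\|^2\leq(b^{4\beta}+1/T)V_k$. The remainders are independent across groups, so their contribution has conditional second moment at most
\[
\eta^{-2}N^{-2}(b^{4\beta}+1/T)\textstyle\sum_{k:N_k\geq1}V_k .
\]
Since $Nb^d\geq\kappa$, Lemma \ref{l:count} with $\zeta=\kappa^{-1/2}$ gives
\begin{equation}\label{eq:small}
\Pr(N\pi_{k_i}<\kappa^{1/2})\leq C\kappa^{-1/4}.
\end{equation}
By the Cauchy--Schwarz inequality,
\[
\E\sum_{k:N_k\geq1}V_k\leq N\,\E\Big[V_{k_i}\min\Big(1,\frac1{N\pi_{k_i}}\Big)\Big]\leq CN\kappa^{-1/8}.
\]
As $\eta^{-2}\kappa^{-1/8}\to0$, the contribution of the remainders is $o_p(b^{2\beta}+(NT)^{-1/2})$.

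\emph{The linear term.} By (\ref{eq:gbar}), $\E[\psi_k(O_i)\,|\,W_i]$ has mean zero and second moment at most $(b^{2\beta}+1/T)^2V_k$. The rest of $\psi_k$ comes from the dependence of $\Lambda$ on $\nu[M_tu^{0\prime}]$. Write $\varepsilon_{it}=M_{it}-m_t(\xi_i)$. Then $\psi_k(O_i)-\E[\psi_k(O_i)\,|\,W_i]$ is the average over $t$ and $\mathcal C$ of
\begin{equation}\label{eq:lin}
\sum_{j=1}^q\nu_k\Big[A_{t,v_0}\big(\widehat M_t^1,\dots,\widehat M_t^{j-1},\ \varepsilon_{it}\,u_i^{0\prime}\adj(G^j)u^j,\ \widehat M_t^{j+1},\dots,\widehat M_t^q\big)\Big],
\end{equation}
where $\varepsilon_{it}$ and $u_i^0$ are held fixed in the integral. The first row of $G^j$ is $\nu_k[u^{0\prime}]$, and its first column is $\nu_k[u^j]$. Therefore
\[
\widehat M_t^j-(\det G^j)\,\widetilde m_t=\nu_k\big[(m_t(\xi)-\widetilde m_t)u^{0\prime}\big]\adj(G^j)u^j,\qquad u_i^{0\prime}\adj(G^j)\,\nu_k[u^j]=\det G^j .
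\]
By Lemma \ref{l:pilot}(a), the first expression has norm at most $\epsilon V_kD^p$. Also, $qA_{t,v_0}(\varepsilon_{it},\widetilde m_t,\dots,\widetilde m_t)=\partial_mP_t(\widetilde m_t,v_0)\varepsilon_{it}$. So the average of (\ref{eq:lin}) over $\mathcal C$ equals $w_k\,\partial_mP_t(\widetilde m_t,v_0)\varepsilon_{it}$, up to an error of norm at most $\epsilon V_kD_i^p\|\varepsilon_{it}\|$. By Lemma \ref{l:pilot}(c), it differs from $w_ks_{it}$ by a term whose conditional $L^4$ norm given $W_i$ is at most $\epsilon V_kD_i^C$. This term has conditional mean zero. Applying (\ref{eq:mix}), we find that $\psi_k(O_i)-w_ks_i^\cT$ has mean zero and second moment at most
\[
\big(\epsilon^2/T+b^{4\beta}+1/T^2\big)V_k .
\]
Since $\epsilon/\eta\to0$ and $\eta\sqrt T\to\infty$, these differences contribute $O_p(b^{2\beta}/\eta)+o_p((NT)^{-1/2})$.

Finally, $|\cI|^{-1}\sum_i(\omega_{k_i}w_{k_i}-1)s_i^\cT$ has conditional mean zero. Its conditional variance is $o_p(1/(NT))$ by (\ref{eq:mix}) and Lemma \ref{l:weights}. This proves (\ref{eq:score}).

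\medskip\noindent\underline{To show (\ref{eq:jac})}, note that $U_k(v)$ is a polynomial in $v$, whose coefficients are U-statistics with kernels of second moment at most $V_k$. The coefficients of $S$ are thus $O_p(1/\eta)$, and $\partial_vS(v)-\partial_vS(0)=O_p(\epsilon^{1/2}/\eta)=o_p(1)$ uniformly over the ball. By the argument used for the mean, now with $P_t^*=\partial_vP_t(\cdot,0)$ and Lemma \ref{l:pilot}(a),
\[
\big\|\E\,\partial_vU_k(0)+w_k\E[H^\cT(\xi_i)\,|\,k_i=k]\big\|\leq\epsilon V_k .
\]
The variance of $\partial_vU_k(0)$ is at most $V_k/N_k$. Hence
\[
\partial_vS(0)=-\frac1{|\cI|}\sum_{i\in\cI}\omega_{k_i}w_{k_i}\E[H^\cT(\xi_i)\,|\,k_i]+O_p\big((\epsilon+N^{-1/2})/\eta\big).
\]
As $H^\cT$ is bounded, Lemma \ref{l:weights} and the law of large numbers give (\ref{eq:jac}).

\medskip\noindent\underline{To conclude}, sum over folds with weights $|\cI||\cT|/(NT)$. We obtain
\[
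\widehat S(\theta_0)=\frac1N\sum_is_i+O_p(b^{2\beta}/\eta)+o_p\big((NT)^{-1/2}\big)=o_p(\epsilon),
\]
and $\partial\widehat S/\partial\theta'=-H+o_p(1)$ uniformly on the ball of radius $\epsilon^{1/2}$ around $\theta_0$. With probability tending to one, $\theta\mapsto\theta+H^{-1}\widehat S(\theta)$ is then a contraction of this ball into itself. So $\widehat S$ has exactly one root in the ball, at distance $o_p(\epsilon)$ from $\theta_0$. Since $\|\widetilde\theta-\theta_0\|\leq C\epsilon$, this root is $\widehat\theta$. Integrating the Jacobian between $\theta_0$ and $\widehat\theta$ gives $\widehat\theta-\theta_0=(H+o_p(1))^{-1}\widehat S(\theta_0)$. Both claims follow.

\paragraph{\underline{Proof of Corollary \ref{c:normal}.}}
If $\Delta_{NT}=O(1)$, then $N=O(T^{2\beta-1})$ and $T=O(N^{4\beta/d-1})$, so $\ln(NT)=O(\ln n)$. The stated $b$ satisfies (\ref{eq:K}), and $\kappa_0\leq\kappa\leq(2\kappa_0)^d$ when $\beta>1$. Hence
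\begin{equation}\label{eq:rate}
b^{2\beta}/\eta=O\big(\kappa_0^{2\beta+1}(T^{-\beta}+N^{-2\beta/d})\big),
\end{equation}
which is $o((NT)^{-1/2})$. By Assumption \ref{a:reg}(ii), the $s_{it}$ are martingale differences and $\Var(\sqrt Ts_i)=H$. Burkholder's inequality bounds the fourth moments of $\sqrt Ts_i$, so Lyapunov's theorem applies across individuals.

\paragraph{\underline{Proof of Theorem \ref{t:lower}.}}
\underline{For part (a)}, let $r_{NT}$ be the claimed order. By Theorem \ref{t:upper} and (\ref{eq:rate}), $\risk=O(\kappa_0^{2\beta+1}r_{NT})$ for every sufficiently slow $\kappa_0\to\infty$. If $\risk/r_{NT}$ diverged along a subsequence, we could choose $\kappa_0^{2\beta+1}=o(\risk/r_{NT})$ along it, a contradiction.

\medskip\noindent\underline{For parts (b) and (c)}, we compare one DGP with a mixture of DGPs.\footnote{We use random-sign bumps as in Robins \textit{et al.} (2009), placing the types on their flat parts as in Kennedy \textit{et al.} (2024). The second-moment calculation with hidden signs is in the spirit of Banks \textit{et al.} (2018). For moment matching in Gaussian mixtures, used in Proposition \ref{p:mom}, see Wu and Yang (2020).} Notation in this construction is local. Fix positive integers $J$ and $m$, and an amplitude $0<a\leq\frac12(mJ)^{-\beta}$.

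\emph{Types.} Draw independently a cell $k_i$ uniform on $\{0,\dots,J-1\}^d$, a point $y_i^0$ uniform on $[1/3,2/3]^d$, a Binomial$(m,1/2)$ variable $j_i'$, and $j_i''$ uniform on $\{0,\dots,m\}$. Let $j_i=j_i'+2j_i''$. Let $y_i$ be $y_i^0$ with its first coordinate replaced by $(j_i+y^0_{i1})/(3m+1)$. Set
\[
\xi_i=(k_i+y_i)/J,\qquad\varsigma_i=(-1)^{j_i}.
\]
The density of $\xi_i$ is at most $3^{d+1}$. An $m$-th finite difference annihilates polynomials of lower degree, so
\begin{equation}\label{eq:match}
\E[\varsigma_i\,y_{i1}^l\,|\,k_i,y_i^0]=0,\qquad l=0,\dots,m-1 .
\end{equation}

\emph{Outcomes.} Choose a smooth function $\chi$ with compact support in $(0,1)^d$, such that $|\chi|\leq1$, $\chi(y_i)=\varsigma_i$, and derivatives of order $l$ are $O(m^l)$. Given signs $\sigma_{kt}\in\{-1,1\}$, which play the role of time effects, let $g_t(\xi)=a\,\sigma_{kt}\,\chi(J\xi-k)$ on cell $k$. The function $g_t$ is $\beta$-smooth, and $|g_t|\leq1/2$. Let the pairs $(X_{it},Y_{it})$ be independent over time given $\xi_i$, with probabilities
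\[
\PP_\sigma:\ \tfrac14\big(1+g_t(\xi_i)x\big)\big(1+g_t(\xi_i)y\big),\qquad\qquad\PP_*:\ \tfrac14(1+a^2xy).
\]
Under $\PP_\sigma$, $\theta_0=0$ and $\alpha_t=F^{-1}((1+g_t)/2)$. Under $\PP_*$, $\alpha_t=0$ and $\theta_0=\theta_*:=F^{-1}((1+a^2)/2)\asymp a^2$. In both cases $\overline\ell_t$ is a polynomial of degree at most two in $g_t(\xi)$, and is strongly concave in $(\alpha,\theta)$. So Assumptions \ref{a:het} and \ref{a:reg} hold, and $c\leq H_t(\xi)\leq C$.

Let $\overline\PP$ be the average of $\PP_\sigma$ over independent uniform signs. Since $g_t(\xi_i)^2=a^2$, the likelihood ratio of one pair under $\PP_\sigma$ relative to $\PP_*$ is
\[
1+a\,\sigma_{k_it}\,\varsigma_i\,z_{it},\qquad z_{it}=\frac{X_{it}+Y_{it}}{1+a^2X_{it}Y_{it}} .
\]
Under $\PP_*$, $\E z_{it}=0$ and $\tau:=a^2\,\E z_{it}^2\leq2a^2$. Let $N_k$ be the number of individuals in cell $k$.

We bound the total variation distance by conditioning on variables whose law is the same under $\PP_*$ and $\overline\PP$. Suppose that the conditional $\chi^2$ divergence is at most $e^\Upsilon-1$ whenever $\Upsilon\leq1/4$. Then the conditional total variation distance is at most $2\sqrt\Upsilon$ in all cases, so $\TV(\overline\PP,\PP_*)\leq2\sqrt{\E\Upsilon}$. We consider two designs for the moments. In both, $h_i^B$ is recorded as an auxiliary variable in one period of block $B$, and $\varphi_B(\xi)=\varphi(\xi)=\xi$.

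\emph{Design I.} Let $h_i^B=\xi_i$. Conditional on the types,
\[
1+\chi^2=\prod_{k,t}\ \sum_{l\geq0}\binom{N_k}{2l}\tau^{2l}\leq e^\Upsilon,\qquad\Upsilon=T\tau^2\sum_k\binom{N_k}2,
\]
because $\binom{N_k}{2l}\leq\binom{N_k}2^l/l!$. As $\E\sum_k\binom{N_k}2\leq N^2/(2J^d)$,
\begin{equation}\label{eq:tvI}
\TV(\overline\PP,\PP_*)\leq3a^2N\,T^{1/2}J^{-d/2}.
\end{equation}

\emph{Design II.} Let $m=2L+1$ and $h_i^B=(k_i+e_i^B)/J$, where the coordinates of $e_i^B$ are Bernoulli with mean vector $y_i$, independent across coordinates and blocks. Then $\E_\xi h_i^B=\xi$ and $\|h_i^B-\xi_i\|\leq\sqrt d/J$. So Assumption \ref{a:inj} holds if $J\geq\sqrt T$. Given $k_i$ and $y_i$, the probability of any value of the $2L$ moments is a polynomial in $y_{i1}$ of degree at most $2L$. By (\ref{eq:match}), $\varsigma_i$ is a uniform sign that is independent of $k_i$ and of the moments. Conditional on the cells and the moments,
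\[
1+\chi^2=\prod_k\E\prod_{i:k_i=k}\ \prod_{t=1}^T(1+\tau\varsigma_i'\sigma_t'),
\]
where $\varsigma_i'$ and $\sigma_t'$ are independent uniform signs. The $k$-th factor is the sum of $\tau^{|E|}$ over the edge sets $E$ of the complete bipartite graph on $N_k+T$ vertices in which every degree is even. Each such set is an edge-disjoint union of cycles. The factor is therefore at most the product of $1+\tau^{2l}$ over all cycles, with $2l\geq4$ the length of the cycle. There are at most $(N_k(N_k-1)T^2)^{l/2}/(2l)$ cycles of length $2l$. Let $\Upsilon_k=N_k(N_k-1)T^2\tau^4$ and $\Upsilon=\sum_k\Upsilon_k$. If $\Upsilon\leq1/4$, then
\[
\ln(1+\chi^2)\leq\sum_k\sum_{l\geq2}\Upsilon_k^{l/2}/(2l)\leq\Upsilon .
\]
As $\E\Upsilon\leq16a^8N^2T^2J^{-d}$,
\begin{equation}\label{eq:tvII}
\TV(\overline\PP,\PP_*)\leq8a^4NT\,J^{-d/2}.
\end{equation}

\emph{Part (b).} If $\TV(\overline\PP,\PP_*)<1/2$, then $\risk\geq\theta_*/2$. Otherwise, for some estimator and some $x<\theta_*/2$, the event $|\check\theta|\leq x$ would have probability at least $3/4$ under $\overline\PP$ and at most $1/4$ under $\PP_*$. Take $m=2L+1$ and $a=\frac14(mJ)^{-\beta}$. With $J=\lceil(N^2T)^{1/(4\beta+d)}\rceil$, the bound (\ref{eq:tvI}) is below $1/2$, which gives the second term in (\ref{eq:lb}). With
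\begin{equation}\label{eq:J}
J=\Big\lceil\max\big\{\sqrt T,\ (NT)^{2/(8\beta+d)}\big\}\Big\rceil,
\end{equation}
the bound (\ref{eq:tvII}) is at most $1/32$, which gives the third term. For the first term, compare $\PP_*$ at $a=0$ and at $a^2=c(NT)^{-1/2}$, in Design I. The $\chi^2$ divergence is $(1+a^4)^{NT}-1\leq e^{c^2}-1$.

\emph{Part (c).} Suppose that an estimator $\check\theta$ satisfies (\ref{eq:clt}) along every sequence in $\mathcal P$. Fix a small $\delta>0$, and set $m=2L+1$, $a^2=\delta(NT)^{-1/2}$ and $J=\lfloor(2a)^{-1/\beta}/m\rfloor$. Then $J\geq c(\sqrt{NT}/\delta)^{1/(2\beta)}$ for large $n$. The probability that $\check\theta>\theta_*$ tends to $1/2$ under $\PP_*$. It is at most $1/2-c\delta+o(1)$ under $\PP_\sigma$, uniformly in $\sigma$. Hence $\TV(\overline\PP,\PP_*)\geq c\delta-o(1)$ in any design that lies in $\mathcal P$.

If $\Delta_{NT}\not\to0$, one of two cases holds along a subsequence. In the first, $\sqrt{NT}\geq cN^{2\beta/d}$. Then $J^d\geq cN\delta^{-d/(2\beta)}$, and (\ref{eq:tvI}) is at most $C\delta^{1+d/(4\beta)}$. In the second, $\sqrt{NT}\geq cT^\beta$. Then $J\geq\sqrt T$ for small $\delta$, and (\ref{eq:tvII}) equals $8\delta^2J^{-d/2}\to0$. Either case gives a contradiction when $\delta$ is small.

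\paragraph{\underline{Proof of Corollary \ref{c:sharp}.}}
Part (a) is Corollary \ref{c:normal} and Theorem \ref{t:lower}(c). Sufficiency in part (b) follows from Theorem \ref{t:lower}(a). For necessity, multiply (\ref{eq:lb}) by $\sqrt{NT}$, and use
\[
\sqrt{NT}\,(N^2T)^{-\frac{2\beta}{4\beta+d}}=\big(\sqrt{NT}\,N^{-2\beta/d}\big)^{\frac d{4\beta+d}},\qquad\sqrt{NT}\,(NT)^{-\frac{4\beta}{8\beta+d}}\to\infty .
\]
In the range of part (c), $T^{-\beta}$ is the largest term in Theorem \ref{t:lower}(a), and it attains the minimum in (\ref{eq:lb}).

\paragraph{\underline{Proof of Theorem \ref{t:pairs}.}}
The DGPs used for Theorem \ref{t:lower}(b) satisfy the two added conditions, and the minimum in (\ref{eq:lb}) is of order $1/T$ here. This gives the lower bound. If $T\leq N^{2/d}$ or $T\leq N^{4/d-1}$, the upper bound follows from Theorem \ref{t:lower}(a). Otherwise, $b_0=\max\{T^{-1/2},(N^2T)^{-1/(4+d)}\}$ satisfies $cN^{-3/(2d)}\leq b_0\leq N^{-1/d}$, and it suffices to attain the rate $b_0^2$.

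\emph{The estimator.} Use a single fold, with $q=30d$ and $b=(C_0/N)^{1/d}$ for a large constant $C_0$. Subdivide each group into subcubes of side $b_1\in[b_0,2b_0]$. The proof of Lemma \ref{l:pilot} uses (\ref{eq:K}) only through $T^{-1/2}\leq b\leq n^{-1/(5d)}$, so the lemma applies. Note that $\epsilon^q+b^3\leq Cb_1^2$. In each group of an active cube, cut the members of $\cI$, in order of their indices, into batches of $q+2$, and discard those left over. \emph{Keep} a batch if the moments $h^*$ of its first two members lie in the same subcube. For a polynomial $P$ of degree at most $q$, let
\[
\Phi(x,y,z)=P(z)+\tfrac12P'(z)(x+y-2z)+\tfrac12P''(z)[x-z,y-z].
\]
Let $\Phi(x,y;z_1,\dots,z_q)$ be the symmetric function, affine in each $z_l$, that equals $\Phi(x,y,z)$ when all $z_l=z$. Take $P=P_t(\cdot,v)$, and evaluate $\Phi$ at the vectors $M_{it}$ of the members of a batch. Let $S(v)$ be the average over $t\in\cT$ and over kept batches. The estimator is the root of $S(\theta-\widetilde\theta)$ closest to $\widetilde\theta$.

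\emph{The number of kept batches.} Call group $k$ good if $\pi_k\geq\zeta b^d$ and $\Pr(\|h_i^*-\varphi(\xi_i)\|\leq C_1b_1\,|\,k_i=k)\geq1/2$. By Lemma \ref{l:count} and Markov's inequality, good groups have total probability at least $3/4$, for constants $\zeta$ and $C_1$ that do not depend on $C_0$. There are at most $N/(\zeta C_0)$ of them. A fraction $o_p(1)$ of $\cI$ lies in inactive cubes, by (\ref{eq:active}) below. So for $C_0$ large, good groups contain at least $cN$ batches with probability tending to one.

In a good group, half of the conditional probability lies in $O((b/b_1)^d)$ subcubes. By the Cauchy--Schwarz inequality, each batch is kept with probability at least $c(b_1/b)^d$, independently given the labels. As $N^2b_1^d\to\infty$, at least $cN^2b_1^d$ batches are kept with probability tending to one.

Next, for a cube $Q$ of side $a\geq T^{-1/2}$, Assumption \ref{a:inj} gives
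\[
\E_\xi\big[D_i^C\mathbf 1\{h_i^*\in Q\}\big]\leq C\big(1+\operatorname{dist}(\varphi(\xi),Q)/a\big)^{-d-1}.
\]
Integrating against the bounded density, $\E[D_i^C\mathbf 1\{h_i^*\in Q\}]\leq Ca^d$. Summing over all ordered $(q+2)$-tuples, the total of $\prod_lD_l^C$ over kept batches has expectation at most $CN^{q+2}b_1^db^{qd}=O(N^2b_1^d)$. Its average over kept batches is thus $O_p(1)$.

\emph{The error.} Condition on the pilot sample and on all $W_i$. The conditional mean of $\Phi$ is $\Phi$ evaluated at the vectors $m_t(\xi_i)$. With $D=\prod_lD_l$, these satisfy $\|x-y\|\leq Cb_1D$ and $\|z_l-x\|\leq CbD$. Expand $P$ in homogeneous terms around $\mu=(x+y)/2$. The terms of degree $0$, $1$ and $2$ contribute $P(\mu)$, $0$ and $\frac12P''(\mu)[x-\mu,y-\mu]$, whatever the $z_l$. Higher terms contribute $O(b^3D^C)$. Hence the conditional mean is
\[
\tfrac12\big(P(x)+P(y)\big)+O(b_1^2D^C).
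\]
By Lemma \ref{l:pilot}(b), (\ref{eq:mix}), and independence across batches,
\[
S(v_0)=O_p\big(b_1^2+(TN^2b_1^d)^{-1/2}\big)=O_p(b_0^2).
\]
The same expansion applied to $\partial_vP_t(\cdot,0)$, with Lemma \ref{l:pilot}(a), shows that $-\partial_vS(0)$ is within $o_p(1)$ of an average of matrices $H_t(\xi_i)\geq cI$. The coefficients of $S$ are $O_p(1)$. The contraction argument in the proof of Theorem \ref{t:upper} then gives an error $O_p(b_0^2)$.

\paragraph{\underline{Proof of Proposition \ref{p:mom}.}}
For part (a), use Design II with $J=\lceil(NT)^{2/(8\beta+d)}\rceil$. The restriction $J\geq\sqrt T$ was needed only for Assumption \ref{a:inj}.

For part (b), the first two terms in (\ref{eq:lb}) are unaffected, since they were obtained with the types revealed. For the third, take $m=\lceil\ln N\rceil$, $J$ as in (\ref{eq:J}), and $a=\frac14(mJ)^{-\beta}$. The time average of the measurements is sufficient for $\xi_i$. After centering at $k_i/J$ and scaling by $\sqrt T$, its first coordinate is $\mathcal N(x,1)$ with $x=\sqrt Ty_{i1}/J\in[0,1]$. Its other coordinates do not depend on $j_i$.

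The $\mathcal N(x,1)$ density is $\phi(z)\sum_lx^l\mathrm{He}_l(z)/l!$, where $\phi$ is the standard normal density and the Hermite polynomials satisfy $\int|\mathrm{He}_l|\,\phi\leq\sqrt{l!}$. By (\ref{eq:match}), the laws of $k_i$ and the measurements given $\varsigma_i=1$ and given $\varsigma_i=-1$ are within $\sum_{l\geq m}(l!)^{-1/2}=o(1/N)$ in total variation. Up to a total variation error $o(1)$, all the signs $\varsigma_i$ are thus independent of the cells and the measurements. The outcomes depend on $\xi_i$ only through $(k_i,\varsigma_i)$. So (\ref{eq:tvII}) holds up to $o(1)$, and $\risk\geq ca^2$.

\setcounter{equation}{0}\renewcommand{\theequation}{S\arabic{equation}}
\bigskip
\begin{center}{\Large SUPPLEMENTAL MATERIAL}\end{center}
\section*{S1\quad Proofs of technical lemmas}

\paragraph{\underline{Lemma \ref{l:pilot}.}}
\emph{The pilot estimates.} The statements in this part hold with probability tending to one, for each half $\cT$ and hence for both. We use repeatedly that $NT\leq n^C$ and that all moments are bounded. First, $\max_i\|h_i^*-\varphi(\xi_i)\|\leq\rho$ in the pilot sample, since $\rho\sqrt T\geq n^{3/10}$. The centers $c_k$ in active cubes are therefore bounded, and pilot members of the same coarse cube have types within $C\rho$ of each other. Moreover, at most $C\rho^{-d}\leq Cn^{1/5}$ coarse cubes are occupied. So inactive cubes hold a fraction at most $Cn^{-3/10}\leq C\rho$ of the pilot sample.

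Condition on the types and on the $h_i^*$. For an active cube, $t\in\cT$, $|\gamma|\leq q$, and fixed $(\alpha,\theta)$, the pilot mean of $\partial^\gamma\ell_{it}$ averages at least $\sqrt n$ independent terms. By Rosenthal's inequality, it deviates from its expectation by more than $n^{-1/5}$ with probability $O(n^{-j/20})$, for every $j$. Take a union bound over cubes, periods, and a grid of mesh $1/n$ in $\mathcal A\times\Theta$. The derivatives of order up to $q+1$ are all at most $\sqrt n$, which controls the values between grid points. Thus, for every pilot member $i$ of an active cube $g$,
\begin{equation}\label{eq:ulln}
\sup_{\alpha,\theta}\Big|\text{pilot mean of }\partial^\gamma\ell_{\cdot t}(\alpha,\theta)\text{ in }g\ -\ \partial^\gamma\overline\ell_t(\xi_i,\alpha,\theta)\Big|\leq C\rho .
\end{equation}
It follows that the pilot criterion, divided by the number of pilot observations, is uniformly within $C\rho$ of the pilot mean of $\frac1T\sum_t\max_\alpha\overline\ell_t(\xi_i,\alpha,\theta)$. The latter function is bounded and Lipschitz in $\theta$. By Hoeffding's inequality and a grid, its pilot mean is uniformly within $C\rho$ of $\mathcal L(\theta)$. Assumption \ref{a:reg}(iv) then gives $\|v_0\|^2\leq C\rho=C\epsilon^2$.

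Let $\xi_g$ be the type of a pilot member of $g$, and let $x=\|\widetilde\alpha_{gt}-\alpha_t(\xi_g)\|$. The gradient of $\overline\ell_t(\xi_g,\cdot,\widetilde\theta)$ at $\alpha_t(\xi_g)$ is $O(\epsilon)$. Strong concavity and (\ref{eq:ulln}) give $cx^2\leq C\epsilon x+C\rho$, so $x\leq C\epsilon$. Hence $\widetilde\alpha_{gt}$ is interior, and $\partial_a\ell_{\widetilde m_t}(0,0)=0$. By (\ref{eq:ulln}), $\|\widetilde m_t-m_t(\xi_g)\|\leq C\rho$, and $\widetilde J=-\partial^2_{aa'}\ell_{\widetilde m_t}(0,0)\geq(c/2)I$.

\emph{The polynomial.} By the implicit function theorem, $\Psi$ is defined and has bounded derivatives on a ball of fixed radius around $(\widetilde m_t,0)$. So $P_t$ has bounded coefficients. Strong concavity and Assumption \ref{a:het} imply that $\alpha_t$ is Lipschitz, and hence so are $\Pi_t$ and $H_t$.

Let $e=\epsilon+\|\xi_i-\xi_g\|$. Injectivity gives $e\leq C\epsilon D_i$. Moreover, $\|m_t(\xi_i)-\widetilde m_t\|\leq Ce$, and $a^*=\alpha_t(\xi_i)-\widetilde\alpha_{gt}=O(e)$. We prove (a)--(c) with $e$ in place of $\epsilon D_i$. All left-hand sides are bounded, so we may assume that $e$ is below a small constant.

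Differentiating $\Psi$ at $(\widetilde m_t,0)$, and indexing blocks of $m$ by the derivatives they contain,
\[
\partial_v\Psi=\widetilde m_{\theta\theta}+\widetilde m_{\theta\alpha}\widetilde J^{-1}\widetilde m_{\alpha\theta},\qquad(\partial_m\Psi)\,x=x_\theta+\widetilde m_{\theta\alpha}\widetilde J^{-1}x_\alpha .
\]
The first matrix is $-H_t(\xi_i)+O(e)$, which gives (a). Next, $\widetilde m_{\theta\alpha}\widetilde J^{-1}=\Pi_t(\xi_i)+O(e)$. The first-derivative entries of $M_{it}-m_t(\xi_i)$ are within $Ce$, in conditional $L^4$ norm, of the scores at the true values. This gives (c).

For (b), write $m=m_t(\xi_i)$. Up to a constant, $\ell_m$ is the Taylor polynomial of order $q$ of $\overline\ell_t(\xi_i,\cdot,\cdot)$ at $(\widetilde\alpha_{gt},\widetilde\theta)$. The gradient of $\overline\ell_t$ vanishes at the true values, so the gradient of $\ell_m$ at $(a^*,v_0)$ is $O(e^q)$. Since $\ell_m$ is strongly concave in $a$ near zero, $a(m,v_0)-a^*=O(e^q)$. Hence $\Psi(m,v_0)=O(e^q)$. Finally, $P_t(m,v_0)-\Psi(m,v_0)=O(e^{q+1})$.

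\paragraph{\underline{Lemma \ref{l:bias}.}}
Fix $t$ and $\mathcal C$. For a $\beta$-smooth scalar function $f$ and points $W_1,\dots,W_{R+1}$ in group $k$, let $\mathcal D^j_f(W_1,\dots,W_{R+1})$ be the determinant whose $l$-th column is $(u_l^{j\prime},f(\xi_l))'$. We claim that
\begin{equation}\label{eq:detbound}
|\mathcal D^j_f|\leq C\delta\textstyle\prod_lD_l^C,
\end{equation}
with $\delta=b^\beta$ if $u^j$ is replaced by $\overline u^j$, and $\delta=b^\beta+T^{-1/2}$ otherwise.

By (\ref{eq:basic}) and injectivity, the types $\xi_l$ are within $Cb\max_lD_l$ of each other. An entry of $\overline u^j$ of degree $l$ is $b^{-l}$ times a $\beta$-smooth function, and these powers multiply to $b^{-\sigma}$. Lemma \ref{l:det} gives the first case. For the second, subtract $f(\xi_1)$ times the row of ones from the last row. Its entries become $O(b\max_lD_l)$. By (\ref{eq:basic}), replacing $\overline u^j$ by $u^j$ then changes the determinant by at most $C\,b\,(b\sqrt T)^{-1}\prod_lD_l^C$. This proves (\ref{eq:detbound}). The rest of the argument is the same in both cases.

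Let $d_j=\det G^j$ and $\mathcal E^j=d_j\,m_t(\xi)-\widehat M_t^j$. Let $f$ be a coordinate of $m_t$, and $\mathcal E^j_f$ the corresponding coordinate of $\mathcal E^j$. By the formula for a bordered determinant, and by multilinearity in the first $R$ columns,
\[
\mathcal E^j_f(W)=\det\begin{pmatrix}G^j&u^j\\ \nu[fu^{0\prime}]&f(\xi)\end{pmatrix}=\int\mathcal D_f^j(W_1,\dots,W_R,W)\prod_{l=1}^R(u^0_l)_l\ d\nu^{\otimes R},
\]
where $(u^0_l)_l$ is the $l$-th entry of $u^0$ at $W_l$. So $\|\mathcal E^j\|\leq C\delta D^C\nu[D^C]$. Now multiply by a $\beta$-smooth function $g(\xi)$, integrate over $W$, and antisymmetrize. This gives Andr\'eief's identity:
\[
\nu[g\,\mathcal E^j_f]=\frac1{(R+1)!}\int\mathcal D^j_f\,\mathcal D^0_g\ d\nu^{\otimes(R+1)} .
\]
By (\ref{eq:detbound}), $|\nu[g\,\mathcal E^j_f]|\leq C\delta^2\nu[D^C]$. Here and below we use $\nu[D^x]\,\nu[D^y]\leq\nu[D^{x+y}]$.

Let $A^*$ be the symmetric $q$-linear map of $P_t^*$, and expand
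\[
\nu\big[A^*(d_1m_t-\mathcal E^1,\dots,d_qm_t-\mathcal E^q)\big].
\]
The term with no $\mathcal E^j$ is $(\prod_jd_j)\,\nu[P_t^*(m_t(\xi))]$. A term with exactly one $\mathcal E^j$ is a product of the other determinants and a sum of integrals $\nu[g\,\mathcal E_f^j]$. Each such $g$ is a polynomial in $m_t(\xi)$, hence $\beta$-smooth. Terms with two or more $\mathcal E^j$ are covered by the pointwise bound. As $|d_j|\leq C\nu[D^C]$, all terms but the first are $O(\delta^2\nu[D^C])$. Averaging over $t$ and $\mathcal C$ proves the lemma.

\paragraph{\underline{Lemma \ref{l:weights}.}}
Fix $i\in\cI$ and write $k=k_i$. It suffices to show that $\E(\omega_kw_k-1)^2\to0$.

By (\ref{eq:small}) and Chebyshev's inequality, group $k$ has at least $\kappa^{1/2}/4$ members in each sample, except with probability $O(\kappa^{-1/4})$. Since $N\rho^d\geq n^{4/5}$, Lemma \ref{l:count} with $a=\rho$ and $\zeta=n^{-1/5}$ gives in the same way
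\begin{equation}\label{eq:active}
\Pr(\text{the coarse cube of }i\text{ is inactive})=O(n^{-1/10}).
\end{equation}
So $k$ is retained with probability tending to one. When $\beta=1$, $\omega_kw_k$ is the indicator of retention, and the proof is complete.

Let $\beta>1$. Let $G^\circ_{\mathcal C}$ be the second moment matrix, given $k$, of the monomials of degree at most $p$ in $x=(\varphi_{\mathcal C}(\xi_i)-c_{k,\mathcal C})/b$. Let $w_k^\circ=\avg_{\mathcal C}(\det G^\circ_{\mathcal C})^q$, an average of nonnegative terms. Then $|w_k-w_k^\circ|\leq V_k/(b\sqrt T)\leq V_k/\kappa$. Also, $\widetilde w_k$ is a polynomial in sample means. Given that there are $\widetilde N$ pilot members, $\E|\widetilde w_k-w_k|\leq V_k\widetilde N^{-1/2}$.

Let $\mathcal G$ be the event that $k$ is retained and $|\widetilde w_k-w_k^\circ|+|w_k-w_k^\circ|\leq\eta^2$. By Markov's inequality, $\Pr(\mathcal G^c)=O(\eta^{-2}\kappa^{-1/4}+n^{-1/10})$. Since $|\omega_kw_k|\leq V_k/\eta$, the Cauchy--Schwarz inequality gives
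\[
\E\big[(\omega_kw_k-1)^2\mathbf 1_{\mathcal G^c}\big]\leq C\eta^{-2}\Pr(\mathcal G^c)^{1/2}\to0 .
\]
On $\mathcal G$, we have $|\omega_kw_k-\omega_k\widetilde w_k|\leq\eta$ and $\omega_k\widetilde w_k\in[-\eta,1]$. Moreover, $\omega_k\widetilde w_k=1$ if $w_k^\circ\geq2\eta$. It remains to show that $\Pr(w^\circ_{k_i}<2\eta)\to0$.

Fix $\zeta\in(0,1)$, and consider the groups with $\pi_k\geq\zeta b^d$ and $\E[D_i\,|\,k_i=k]\leq1/\zeta$. By Lemma \ref{l:count} and Markov's inequality, they have total probability at least $1-C\zeta^{1/2}$. In such a group, (\ref{eq:basic}) shows that $\|\varphi(\xi_i)-c_k\|\leq C_\zeta b$ with conditional probability at least $1/2$. By injectivity, these types lie in a convex set $\mathcal X\subset[0,1]^d$ of diameter $O(b)$.

The singular values of the Jacobian of $\varphi$ lie in $[c,C]$. By the Cauchy--Binet formula, at a given point of $\mathcal X$ some $d\times d$ submatrix, with rows $\mathcal C$, has singular values bounded away from zero. The Jacobian is H\"older continuous because $\beta>1$. So for large $n$, $\varphi_{\mathcal C}$ is bi-Lipschitz on $\mathcal X$, with uniform constants. The conditional density of $\xi_i$ is at most $C/(\zeta b^d)$. The conditional law of $x$ therefore dominates a measure of mass at least $1/2$, with density at most $C_\zeta$, supported in a ball of radius $C_\zeta$.

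The zero set of a nonzero polynomial has Lebesgue measure zero. By compactness, the volume of the part of this ball where $|Q(x)|\leq y$ tends to zero with $y$, uniformly over polynomials $Q$ of degree at most $p$ with unit coefficient vector. Hence the smallest eigenvalue of $G^\circ_{\mathcal C}$ is bounded away from zero, and $w_k^\circ\geq c_\zeta>0$. Since $\eta\to0$, we obtain $\limsup\Pr(w^\circ_{k_i}<2\eta)\leq C\zeta^{1/2}$. As $\zeta$ is arbitrary, the lemma follows.

\end{document}
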